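# Acceleration Meets Lazy Updates: Faster Sampling and Counting of Linear Extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample a linear extension of any $n$-element partial order, within total variation distance $\delta$ of uniform, in expected time $O(n^2\log(n/\delta))$. This improves the $O(n^3\log(n/\delta))$ bound of Bubley and Dyer. It is optimal up to the logarithm when the order is given as a matrix.

We also estimate the number of linear extensions within a factor $1\pm\epsilon$ in time $\widetilde O(n^{5/2}\epsilon^{-2})$, improving their $\widetilde O(n^5\epsilon^{-2})$ bound. For Hasse diagrams of bounded degree the time is $\widetilde O(n^2\epsilon^{-2})$.

Both algorithms use an accelerated Hamiltonian walk. For counting, we reweight the walk to reduce its width, which makes it stable enough to be simulated with lazy updates.

## 1 Introduction

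This paper concerns two classical problems about a partial order $P=([n],\prec)$. A *linear extension* is an ordering of $[n]$ in which $u$ comes before $v$ whenever $u\prec v$, and $e(P)$ denotes their number. Given the matrix of $\prec$ and $\delta,\epsilon\in(0,1/2)$, we want a random linear extension $\sigma$ and a number $\widehat e$ with
$$d_{\rm TV}(\sigma,\text{uniform})\le\delta,\qquad \Pr\big[\,|\widehat e-e(P)|\le\epsilon\, e(P)\big]\ge 3/4. \tag{1}$$

Exact counting is #P-complete [BW91]. Polynomial-time algorithms for (1) come from volume computation [DFK91, Mat91] and from Markov chains that swap adjacent elements [KK91]. Bubley and Dyer [BD99] sample in time $O(n^3\log(n/\delta))$ and count in time $\widetilde O(n^5\epsilon^{-2})$, where $\widetilde O$ hides powers of $\log(n/\epsilon)$. Later work gave exact samples [Hub06] and better estimators [BGHP18] with the same exponents, and a faster sampler for special orders of height two [Hub14].

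General polytope algorithms also apply, with $m\ge n$ constraints. They give time $\widetilde O(m^2n^{\omega-1})$ for sampling [GSTY26], and time $\widetilde O(mn^{3.7}\epsilon^{-2})$ [JLLV26] or about $n^3$ membership queries [LPST26] for volume. We know of no earlier subcubic algorithm for either part of (1).

### 1.1 Our Results

We work in the real RAM model, with unit-cost elementary functions, floors and uniform random reals. Our first result settles the complexity of sampling up to a logarithm.

**Theorem 1.1.** *The sampling problem in (1) can be solved in expected time $O(n^2\log(n/\delta))$. For $\delta,\epsilon\le1/4$, any algorithm for either problem in (1) reads $\Omega(n^2)$ matrix entries in expectation on some input.*

Our second result counts faster than earlier algorithms could sample.

**Theorem 1.2.** *The counting problem in (1) can be solved in time $\widetilde O(n^2\min\{\Delta,\sqrt n\}\,\epsilon^{-2})$, where $\Delta\ge1$ bounds the degrees in the Hasse diagram of $P$.*

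### 1.2 Background: The Ingredients of Fast Sampling and Counting

**Convexity.** The cone $K_P=\{x\in\mathbb R^n: x_u\le x_v\text{ for }u\prec v\}$ consists of $e(P)$ congruent *chambers*, one for each linear extension. Its Gaussian measure is $e(P)/n!$. So is the volume of the order polytope $O_P=K_P\cap[0,1]^n$ [Sta86].

**Acceleration via momentum.** Hamiltonian Monte Carlo with random integration times converges at an accelerated rate [LW22]. Mitra, Srinivasan, Wang and Wibisono [MSWW26] prove this in relative entropy for smooth targets, and their theorem is our main analytic input. Trajectories that reflect off constraints were used for sampling in [PP14, GP14]. An accelerated rate does not bound the running time, because one step may contain many reflections.

**Width reduction and lazy updates.** In $\ell_\infty$-regression, width reduction raises the weights of coordinates that would otherwise move too far [CKMST11]. Adil, Jiang and Kyng [AJK24] showed that an accelerated method can be designed to be *stable*, so that it also admits a dyadic schedule of lazy updates [LV21]. The savings from acceleration and from laziness then combine. Our counting algorithm follows this design, although it uses none of their theorems. Lazy constraint checking for an unaccelerated walk appears in [MV19].

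**Cooling.** A ratio of integrals of size $e^D$ can be estimated from about $D\epsilon^{-2}$ samples of intermediate distributions [ŠVV09]. For volume, these are usually truncated Gaussians [CV18].

### 1.3 Discussion of Techniques

**Collisions are crossings.** A reflection in $K_P$ exchanges the velocities of two particles at the same position. As in classical one-dimensional gases [Har65], the unlabelled particles therefore move freely. A step has $O(n^2)$ reflections from any starting point.

**A stable accelerated walk.** Counting needs about $n$ samples, so we cannot afford $n^2$ time for each. We slow down each element according to the room it has to move. Then few constraints are close to tight at any time, and the others can be checked rarely. To keep long chains from freezing, we let them also move in dyadic blocks.

**Reducing the degree.** A few random pivots identify extra relations that make the Hasse diagram sparse while keeping an $e^{-\widetilde O(\sqrt n)}$ fraction of the extensions. This step is in the spirit of graph containers [KW82] and constraint sampling [Cla95].

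**Future perspectives.** For counting in general orders, a gap of $\sqrt n$ remains between our bounds. We also leave open subquadratic sampling from a sparse Hasse diagram given as a list, and an analysis in finite precision.

## 2 Technical Overview

### 2.1 Sampling via Free Particles

A standard Gaussian restricted to $K_P$ is strongly log-concave, whatever $P$ is. Hence one Hamiltonian step of constant duration reduces relative entropy by a constant factor. A single chamber has relative entropy at most $\log n!$, so $O(\log(n/\delta))$ steps suffice. Each step amounts to sorting the crossings of $n$ random sine curves.

### 2.2 Counting via Width Reduction and Lazy Updates

We find coordinates $\xi$ in which $O_P$ contains a ball of radius $1/\widetilde O(1)$ and lies in an $\ell_1$-ball of radius $\widetilde O(n)$. Every constraint involves only $O(\log n)$ of these coordinates.

Now cool with a Gaussian of precision $\beta$. The $\ell_1$ bound shows that about $n\sqrt\beta$ samples suffice at this precision. The inner ball bounds the width by $\widetilde O(n\Delta/\sqrt\beta)$, and lazy updates simulate a step in time proportional to the width.

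**Runtime.** Omitting logarithms and $\epsilon$, each of the logarithmically many scales of $\beta$ costs
$$\underbrace{n\sqrt\beta}_{\text{samples}}\cdot\underbrace{n\Delta/\sqrt\beta}_{\text{time per sample}}=n^2\Delta .$$
For a general order we first pass to an order $P'$ of degree about $\sqrt n$. The ratio $e(P')/e(P)$ needs about $\sqrt n$ samples of cost $n^2$ each. Both stages take time $n^{5/2}$.

## 3 Fast Billiard Algorithms

### 3.1 The Accelerated Step

Let $K\subseteq\mathbb R^n$ be a polyhedron with nonempty interior, and let $g$ be a maximum of finitely many affine functions. Put
$$f(x)=|x|^2/2+g(x),\qquad \mu\propto e^{-f}\,1_K. \tag{2}$$
A *billiard step* from $x$ draws a velocity $p\sim N(0,I)$ and a uniform time $T\in[0,2\sqrt3]$. It follows $\ddot x=-\nabla f(x)$ for time $T$, reflecting specularly at the facets of $K$, and returns the final position.

**Lemma 3.1.** *A billiard step preserves $\mu$. If it maps a law $\rho$ to $\rho'$, then $\mathrm{KL}(\rho'\|\mu)\le\frac{17}{18}\mathrm{KL}(\rho\|\mu)$.*

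For $K=K_P$ and $g=0$, this gives the following algorithm.

> **Algorithm 1: Sample$(P,\delta)$**
>
> Start with any linear extension $\sigma$. Repeat $\lceil18\log(n^2/\delta^2)\rceil$ times, then return $\sigma$:
> 1. Draw independent standard Gaussians $x_i,p_i$ for $i\in[n]$, and a uniform $T\in[0,2\sqrt3]$.
> 2. Sort by time all crossings in $(0,T)$ of the curves $x_i\cos t+p_i\sin t$.
> 3. Process them in order. When the $j$-th and $(j+1)$-st lowest curves cross, swap $\sigma_j$ and $\sigma_{j+1}$ unless $\sigma_j\prec\sigma_{j+1}$.

### 3.2 Lazy Update Procedure

We write poly for $\mathrm{poly}(n/\epsilon)$. A step has *stationary cost* $\widetilde O(C)$ if, for every $\eta\ge1/\mathrm{poly}$, it has an implementation with the following property. Started from $\mu$, the implementation is exact on an event $\mathcal G$ of probability at least $1-\eta$, and $\mathbb E[\text{time}\cdot1_{\mathcal G}]=\widetilde O(C)$.

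Let $g=0$ and $K=\{y:d_c(y)\ge0\text{ for }c\in[m]\}$, where each $d_c$ is affine with unit gradient. We say that $\mu$ has *width* at most $W$ if
$$\sum_c\mu(d_c\le t)\le Wt\qquad\text{for all }t>0 .$$

The next procedure has parameters $L=\widetilde O(1)$ and $h\ge1/\mathrm{poly}$. It stores each coordinate as $A_i\cos t+A_i'\sin t$, so free motion costs nothing. We call it on $([0,4],[m])$ and stop at time $T$.

> **Algorithm 2: Advance$(I,\mathcal C)$**
> 1. Let $\mathcal C_I$ consist of the $c\in\mathcal C$ with $d_c\le2L|I|$ at the start of $I$. If it is empty, return.
> 2. If $|I|>h$, call Advance with the list $\mathcal C_I$ on the first half of $I$, then on the second half.
> 3. Otherwise, fail if $|\mathcal C_I|>1$. If the single constraint in $\mathcal C_I$ is hit during $I$, reflect at that time.

**Lemma 3.2.** *Suppose that $m\le\mathrm{poly}$ and that each $\nabla d_c$ has $O(\log n)$ nonzero entries. Suppose also that, for some $r\in[1/\mathrm{poly},1]$, the set $K$ contains the ball of radius $r$ about $0$, and any two gradients are opposite or form an angle with sine at least $r$. Then the billiard step has stationary cost $\widetilde O(n+m+W)$.*

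### 3.3 Counting Algorithm

Call an acyclic digraph *$\Delta$-thin* if it has an induced directed path $S$, possibly empty, such that every vertex outside $S$ has degree at most $\Delta$.

**Theorem 3.3.** *Given a $\Delta$-thin digraph with transitive closure $P$, we can estimate $\log e(P)$ within $\epsilon$, with probability $0.9$, in time $\widetilde O(n^2\Delta\epsilon^{-2})$.*

**Theorem 3.4.** *Given any $P$, in time $\widetilde O(n^{5/2}\epsilon^{-2})$ and with probability $0.9$, we can find an $O(\sqrt n)$-thin digraph with transitive closure $P'\supseteq P$ and estimate $\log(e(P)/e(P'))$ within $\epsilon$.*

*Proof of Theorem 1.2.* For each $v$, scan its predecessors in reverse topological order, keeping those that lie below none already kept. This finds the Hasse diagram in time $O(n^2\Delta)$. Abandon the computation if a degree exceeds $\sqrt n$.

If it finishes, apply Theorem 3.3. Otherwise apply Theorem 3.4, then Theorem 3.3 to $P'$, and add the estimates. Use accuracy $\epsilon/4$ in each call. ∎

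## Organization of Appendix

Appendix A collects facts about billiards and proves Lemma 3.1. Appendix B proves Theorem 1.1, and Appendix C proves Lemma 3.2. Appendix D gives the cooling procedure. Appendices E and F prove Theorems 3.3 and 3.4.

## A Preliminaries

Throughout, $n\ge2$ and logarithms are natural unless a base is shown.

**Billiard flows.** In the setting of (2), fix finitely many hyperplanes, called *walls*, that contain all facets of $K$ and all kinks of $g$.

**Fact A.1** (cf. [CFS82, Chapter 6]). *For almost every $(x,p)$, the trajectory meets the walls finitely often in bounded time, transversally and one wall at a time. The flow preserves $\mu\otimes N(0,I)$. Under this law, the expected number of arrivals per unit time at a piece $\Gamma$ of a wall, from a given side, is $(2\pi)^{-1/2}\int_\Gamma\mu\,dS$.*

The usual proof applies to our piecewise quadratic potentials. Liouville's theorem shows that the map from one meeting to the next preserves the finite flux measure. Singular meetings have flux zero, and Poincaré recurrence excludes infinitely many meetings in finite time.

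**Boundary identities.** Let $Q=\{x:s_c(x)\ge0\text{ for all }c\}$, where the $s_c$ are affine with distinct zero sets. For a density $\mu\propto e^{-f}$ on $Q$, put $\lambda_c=|\nabla s_c|^{-1}\int_{Q\cap\{s_c=0\}}\mu\,dS\ge0$. Applying the divergence theorem to $\mu(x)w$ and to $\mu(x)(x-z)$ gives, for fixed $w,z\in\mathbb R^n$,
$$\sum_c\lambda_c\langle w,\nabla s_c\rangle=\int_Q\langle w,\nabla f\rangle\,d\mu, \tag{3}$$
$$\sum_c\lambda_c\,s_c(z)=\int_Q\big(n-\langle x-z,\nabla f\rangle\big)\,d\mu. \tag{4}$$

**Entropy contraction.** We use the following case of [MSWW26, Theorem 1]. In their notation it has $\alpha=1$, $M=0$ and the uniform base density.

**Theorem A.2.** *Let $f\in C^2(\mathbb R^n)$ be $1$-strongly convex with Lipschitz gradient, and let $\mu\propto e^{-f}$. Let $\rho$ have a positive density, a finite second moment and $\mathrm{KL}(\rho\|\mu)<\infty$. Run $\ddot x=-\nabla f$ from $\rho\otimes N(0,I)$ for a uniform time in $[0,2\sqrt3]$. The law $\rho'$ of the final position satisfies $\mathrm{KL}(\rho'\|\mu)\le\frac{17}{18}\mathrm{KL}(\rho\|\mu)$.*

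*Proof of Lemma 3.1.* Invariance follows from Fact A.1. For the inequality, assume $\mathrm{KL}(\rho\|\mu)<\infty$. Then $\rho$ has a density supported on $K$ and a finite second moment.

Let $s_c\ge0$ define the facets of $K$. Let $\psi\ge0$ be convex and $C^2$, with bounded second derivative, and vanish exactly on $(-\infty,0]$. Let $g_k$ be the convolution of $g$ with a symmetric mollifier of radius $1/k$. Then
$$f_k=|x|^2/2+g_k+\sum_c\psi(-ks_c)$$
satisfies the hypotheses of Theorem A.2.

We have $f_k\to f$ uniformly on $K$ and $f_k\to\infty$ outside $K$. By dominated convergence, $\mu_k\propto e^{-f_k}$ tends to $\mu$ in total variation, and $\mathrm{KL}(\rho\|\mu_k)\to\mathrm{KL}(\rho\|\mu)$. Apply Theorem A.2 to $\rho_k=(1-1/k)\rho+\mu_k/k$. By convexity of relative entropy,
$$\mathrm{KL}(\rho_k'\|\mu_k)\le\tfrac{17}{18}\mathrm{KL}(\rho\|\mu_k).$$

Fix $(x,p)$ as in Fact A.1. We claim that the trajectories for $f_k$ converge to the billiard trajectory. Inside $K$, the two forces agree at distance more than $1/k$ from the walls. A transversal crossing of a kink takes time $O(1/k)$ under a bounded force, so its effect vanishes.

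At a facet, the variable $u=-ks_c$ satisfies $u''=-|\nabla s_c|^2\psi'(u)+O(1/k)$ in the rescaled time $kt$. The particle therefore re-enters $K$ after time $O(1/k)$. Up to $o(1)$, its normal velocity is reversed and its tangential velocity is unchanged. Induction over the finitely many meetings proves the claim.

Thus $\rho_k'\to\rho'$ weakly. Joint lower semicontinuity of relative entropy finishes the proof. ∎

## B Guarantees of Algorithm 1

*Proof of Theorem 1.1.* **Convergence.** Let $\mu$ be the standard Gaussian conditioned on $K_P$. Lift $\sigma$ to a point by giving $\sigma_j$ the $j$-th smallest of $n$ independent Gaussians. Given $\sigma$, this point has law $\mu$ conditioned on the chamber of $\sigma$. So its relative entropy from $\mu$ equals that of $\sigma$ from the uniform law.

Run a billiard step from this point. Between meetings, each element follows one of the curves of Algorithm 1. When two incomparable elements meet, they stay on their curves and exchange ranks. When two comparable elements meet, reflection in $x_u=x_v$ exchanges their velocities, so they exchange curves and keep their ranks. Hence one round of Algorithm 1 computes the chamber reached by the billiard step.

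By Lemma 3.1 and data processing, each round multiplies the relative entropy of $\sigma$ by at most $17/18$. It starts at $\log e(P)\le n^2$ and ends at most $\delta^2$. Pinsker's inequality gives (1).

**Running time.** Each pair of curves crosses once in $[0,\pi)$ and again $\pi$ later. It suffices to sort the $\binom n2$ first crossings, and we do so with $n^2$ equal buckets.

The crossing time of $\{i,j\}$ is determined by the direction of $(x_i-x_j,\,p_i-p_j)$. For two different pairs, these vectors form a Gaussian in $\mathbb R^4$ with covariance between $I$ and $3I$. Its density is at most a constant times that of $N(0,3I)$, under which the two times are independent and uniform. So two crossings share a bucket with probability $O(n^{-2})$, and sorting takes expected time $O(n^2)$. Each crossing is then processed in constant time.

**Lower bound.** Suppose an algorithm reads an expected $\kappa n(n-1)$ entries on the antichain. Choose a uniform ordered pair $u\ne v$. With probability at least $1-\kappa$, the algorithm behaves identically on the order whose only relation is $u\prec v$.

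A sampler run on the antichain puts $v$ before $u$ with probability $1/2$, so $\delta\ge1/2-\kappa$. A counter must distinguish $n!$ from $n!/2$, so $\kappa\ge1/2$. ∎

## C Lazy Updates under Stability

*Proof of Lemma 3.2.* Consider the exact stationary trajectory $(y_t,p_t)$ for $t\in[0,4]$. Let $h$ be a small power of two and let $L=\sqrt{2\log(8m/(\eta h))}$.

**Stability.** For every $t$, the variable $\langle\nabla d_c,p_t\rangle$ is a standard Gaussian. Therefore
$$\mathbb E\int_0^4\big(|\langle\nabla d_c,p_t\rangle|-L\big)_+\,dt\le4e^{-L^2/2}.$$
With probability at least $1-\eta/2$, this integral is at most $h$ for every $c$. Then $d_c$ changes by at most $L|I|+h\le2L|I|$ on each interval with $|I|\ge h$. So a constraint discarded at the start of $I$ is not hit during $I$.

**Shortest intervals.** Put $\theta=2Lh<r$. For $c\ne c'$, let $A=K\cap\{d_c\le\theta,\ d_{c'}\le\theta\}$. If the gradients are opposite, then $d_c+d_{c'}\ge2r$ and $A$ is empty. Otherwise, the projection of $A$ onto the plane they span has diameter at most $2\theta/r$.

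For $|w|\le r$, the map $y\mapsto(1-1/n)y+w/n$ sends $K$ into $K$. It has Jacobian at least $1/4$ and increases $|y|^2$ by at most $1$. So the image of $A$ has measure at least $\mu(A)/8$. Taking $w$ from a grid of spacing $3n\theta/r$ in that plane gives disjoint images. Hence
$$\mu(A)=O(n^2\theta^2/r^4).$$

Summing over pairs of constraints and the $4/h$ grid times gives $O(m^2n^2L^2h/r^4)$. This is at most $\eta/2$ for a suitable $h\ge1/\mathrm{poly}$. Outside this event, each interval of length $h$ has at most one listed constraint.

That constraint is hit at most once in the interval. Indeed, the normal coordinate oscillates about $0\in\operatorname{int}K$, so it needs more than time $\pi$ to return. Thus Algorithm 2 is exact with probability at least $1-\eta$.

**Cost.** A check or a reflection takes time $O(\log n)$. There are at most $m+2\sum_I|\mathcal C_I|$ checks. Along the exact trajectory, stationarity gives $\mathbb E|\mathcal C_I|\le2LW|I|$. Each of the $O(\log(1/h))$ levels therefore contributes $O(LW)$ checks in expectation. ∎

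## D Cooling

Given a probability measure $\mu_0$ and an integrable function $H\ge0$, define
$$F(\beta)=-\log\mathbb E_{\mu_0}e^{-\beta H},\qquad \mu_\beta=e^{F(\beta)-\beta H}\mu_0 .$$
Then $F'=\mathbb E_{\mu_\beta}H$ and $F''=-\operatorname{Var}_{\mu_\beta}H$. In particular, $\beta F'(\beta)\le F(\beta)\le\beta\,\mathbb E_{\mu_0}H$.

**Lemma D.1.** *Let $\beta_+=2^J\beta_-$ with $J=O(\log(n/\epsilon))$. For each $b\in\{\beta_-,2\beta_-,\dots,\beta_+/2\}$, suppose we know $D_b\in(0,\mathrm{poly}]$ with $F(b)\le D_b$. Suppose that for $\beta\in[b,2b]$ the measure $\mu_\beta$ has the form (2) in suitable coordinates, and that a billiard step followed by an evaluation of $H$ has stationary cost $\widetilde O(C_b)$.*

*Given a sample of $\mu_{\beta_+}$, we can estimate $F(\beta_+)-F(\beta_-)$ within $\epsilon$, with probability $0.99$, in time $\widetilde O\big(\sum_b(1+D_b\epsilon^{-2})C_b\big)$.*

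*Proof.* Let $\theta=\epsilon^2/(10^4J)$, $N_b=\lceil D_b/\theta\rceil$ and $h_b=b/N_b$. Then $h_bF'(b)\le\theta$. Draw a uniform $U\in[0,1]$, and visit the $N=\sum_bN_b$ values
$$\beta=b+(j+U)h_b,\qquad 0\le j<N_b,$$
in decreasing order. At each value, take $\ell=O(\log(n/\epsilon))$ billiard steps to reach a point $X$. Record $h_bH(X)$, rounded down to a multiple of $\kappa=\epsilon/(3N)$. Output the sum of the records.

**Independent samples.** First suppose that, given $U$, the points are independent exact samples. The mean of the unrounded sum is a Riemann sum of the nonincreasing function $F'\ge0$. Its error is at most $\sum_bh_bF'(b)\le J\theta$. The variance, averaged over $U$, is
$$\sum_bh_b\int_b^{2b}(-F'')\le J\theta .$$
Rounding adds error at most $\epsilon/3$. By Chebyshev's inequality, the total error exceeds $\epsilon$ with probability below $0.001$.

**Near independence.** Fix $U$. Consecutive values $\beta'>\beta$, including the starting value $\beta_+$, satisfy $F(\beta')-F(\beta)\le2\theta$. Hence $\mu_{\beta'}\le2\mu_\beta$.

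Suppose the current point $X'$ has law $\mu_{\beta'}$ and is independent of the earlier records. Let $Z$ be its own record. The nonnegative integer $Z/\kappa$ has mean at most $1/\kappa$, so its entropy is $O(\log(1/\kappa))$. Therefore
$$\mathbb E_Z\,\mathrm{KL}\big(\mathrm{law}(X'\mid Z)\,\big\|\,\mu_\beta\big)=\mathrm{Ent}(Z)+\mathrm{KL}(\mu_{\beta'}\|\mu_\beta)=O(\log(n/\epsilon)).$$

Fix any $\eta\ge1/\mathrm{poly}$. By Lemma 3.1 and Pinsker's inequality, after $\ell$ steps the pair $(Z,X)$ is within total variation $\eta$ of $\mathrm{law}(Z)\otimes\mu_\beta$. By induction, the records and the current point always have joint law within $N\eta$ of the independent case.

**Cost.** Up to total variation $N\eta$, each phase starts from a law bounded by $2\mu_\beta$, and billiard steps preserve this bound. So outside an event of probability $N(N+2\ell)\eta$, every step is simulated exactly, and the expected time spent outside that event is $\widetilde O(\ell\sum_bN_bC_b)$. Choose $\eta$ small enough, and stop the algorithm at $1000$ times this bound. ∎

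## E Width Reduction: Proof of Theorem 3.3

Let $G$ be the thin digraph and $S$ its path. We compute its closure $P$ in time $O(n^2\Delta)$. The polytope $O_P$ is defined by $m=O(n\Delta)$ slacks $s_c\ge0$. These are $x_v-x_u$ for each edge $(u,v)$, and $x_v$ and $1-x_v$ for each $v$. We write $v\in c$ if $s_c$ involves $x_v$.

We use $O(\log n)$ independent uniform points of $O_P$. Each is obtained by running Algorithm 1 and assigning sorted uniform numbers to the result. We treat them as exact, at a total cost of $0.01$ in probability.

### E.1 Scales and Center

The first lemma is due to Edelman, Hibi and Stanley [EHS89]. We include Sidorenko's flow proof [Sid91].

**Lemma E.1.** *Every antichain $A$ satisfies $\sum_{v\in A}e(P-v)\le e(P)$.*

*Proof.* Add a bottom and a top element. For each $u\prec v$, send one unit from $u$ to $v$ for every extension in which $v$ immediately follows $u$.

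The flow into $v$ is $e(P-v)$, because each extension of $P-v$ has exactly one admissible place for $v$ directly after a predecessor. Symmetrically, the flow out of $v$ is $e(P-v)$. So this is an acyclic flow, and its value is $e(P)$. Each of its paths meets $A$ at most once. ∎

Let $\gamma_v(x)=\min_{c\ni v}s_c(x)$. We choose scales and a center as follows.

1. From a first batch of $O(\log n)$ points, compute the empirical median $\bar\gamma_v$ of $\gamma_v$. Let the *scale* $a_v$ be the largest power of two not exceeding $\bar\gamma_v/4$.
2. Let the *center* $z$ be the average of a second, independent batch.

**Lemma E.2.** *With probability $0.99$, we have $s_c(z)\ge a_v$ whenever $v\in c$, and $\sum_{v\in A}1/a_v\le48n$ for every antichain $A$.*

*Proof.* By Chernoff bounds, we may assume that $\Pr[\gamma_v\le\bar\gamma_v]\in[1/3,2/3]$ for every $v$, and that $\gamma_v\ge\bar\gamma_v$ on at least a quarter of the second batch. This gives the first claim.

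Given the other coordinates, $x_v$ is uniform on an interval, and $\gamma_v$ is its distance to the nearer end. The projection of $O_P$ along $x_v$ is $O_{P-v}$. Hence
$$\Pr[\gamma_v\le t]\le2t\,\frac{\operatorname{vol}O_{P-v}}{\operatorname{vol}O_P}=2tn\,\frac{e(P-v)}{e(P)}.$$
Taking $t=\bar\gamma_v$ gives $1/a_v\le8/\bar\gamma_v\le48n\,e(P-v)/e(P)$. Now apply Lemma E.1. ∎

In particular, all scales lie in $[1/(48n),1]$. We now lower the scale of every element of $S$ to $\min_va_v$.

Outside $S$, the elements of scale $a$ have no antichain larger than $48na$. By Dilworth's theorem, repeatedly removing a longest chain partitions them into at most $48na(1+\log n)$ chains. Each removal is a longest-path computation in $G$, so all removals take time $O(n^2\Delta)$.

There are $O(\log n)$ scales. Together with $S$, we have partitioned $P$ into chains $C$, each with one scale $a_C$, such that
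$$\sum_C1/a_C=O(n\log^2n).$$

### E.2 Weights

For a chain $C=(v_1\prec\dots\prec v_k)$, define
$$\xi_{v_j}=(x_{v_j}-x_{v_{j'}})/a_C,$$
where $j'$ is $j$ with its lowest nonzero bit cleared, and $x_{v_0}=0$. These are the coordinates of a Fenwick tree [Fen94]. Put $B=\lfloor\log_2n\rfloor+1$. The coordinates have three properties.

1. Each $x_v$ is $a_v$ times a sum of at most $B$ coordinates of $\xi$, and $x_v$ occurs in at most $B$ of the definitions.
2. The change of variables is triangular, with $dx=\prod_va_v\,d\xi$.
3. On $O_P$ we have $\xi\ge0$ and $\|\xi\|_1\le R:=B\sum_C1/a_C=\widetilde O(n)$. Indeed, the intervals $(j',j]$ with a given lowest bit are disjoint, so their increments sum to at most $1$.

Let $\mu_0$ be uniform on $O_P$. We cool with $H=|\xi-\zeta|^2/2$, where $\zeta=\xi(z)$. In the coordinates $y=\sqrt\beta(\xi-\zeta)$, the measure $\mu_\beta$ has the form (2) with $g=0$.

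Let $\beta_+=8B\log(100m/\epsilon)$. Let $\beta_-$ be the largest number of the form $2^{-J}\beta_+$ that is at most $\epsilon/(2R^2)$.

**Lemma E.3 (Potential).** *For fixed scales, $\mathbb E_zF(\beta)\le R\sqrt\beta\,(1+\log(n+1))$.*

*Proof.* By Prékopa's theorem, $F(\beta)$ is a convex function of $z$. So it suffices to treat a single uniform point $z$.

Partition $O_P$ into cells according to the integer vector $\lfloor\sqrt\beta\,\xi\rfloor$. This vector is nonnegative with sum at most $R\sqrt\beta$, so there are at most $(n+1)^{R\sqrt\beta}$ cells. On the cell of $z$,
$$\beta H\le\tfrac\beta2\,\|\xi-\zeta\|_\infty\|\xi-\zeta\|_1\le R\sqrt\beta .$$
Thus $F(\beta)\le R\sqrt\beta-\log\mu_0(\text{cell of }z)$. The expectation of the last term is the entropy of the partition, which is at most $R\sqrt\beta\log(n+1)$. ∎

### E.3 Bound on the Width

Assign each constraint to its element of largest scale, breaking ties in favor of elements outside $S$. Each element then *owns* at most $\Delta+4$ constraints. If $v$ owns $c$, then $|\nabla_\xi s_c|\le2\sqrt B\,a_v$. So the normalized slack in the $y$-coordinates satisfies
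$$d_c\ge\frac{\sqrt\beta}{2\sqrt B}\cdot\frac{s_c}{a_v}\qquad\text{on }O_P. \tag{5}$$

**Lemma E.4 (Width).** *On the event of Lemma E.2, $\mu_\beta$ has width $\widetilde O(n\Delta/\sqrt\beta)$ for every $\beta\le\beta_+$.*

*Proof.* Condition on all coordinates of $x$ except $x_v$. The law of $x_v$ is then a Gaussian of some standard deviation $\tau_v\ge a_v/\sqrt{\beta B}$, truncated to an interval. Let $M_v$ be the maximum of this conditional density, and let $p_v^\pm$ be its values at the endpoints.

If the mode is within $\tau_v$ of an endpoint, then $M_v\le e^{1/2}\max p_v^\pm$. Otherwise the density is at least $e^{-1/2}M_v$ on an interval of length $2\tau_v$. In both cases,
$$M_v\le2\,(p_v^-+p_v^++1/\tau_v).$$

Integrating over the other coordinates gives $\mathbb E[p_v^-+p_v^+]=\sum_{c\ni v}\lambda_c$, with $\lambda_c$ taken in the $x$-coordinates. We also have $\langle x-z,\nabla H\rangle=2H\ge0$. So Lemma E.2 and (4) give
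$$\sum_va_v\sum_{c\ni v}\lambda_c\le2\sum_c\lambda_cs_c(z)\le2n .$$
Therefore $\sum_va_v\,\mathbb EM_v\le4n+2n\sqrt{\beta B}=\widetilde O(n)$.

Suppose $v$ owns $c$. By (5), the event $d_c\le t$ confines $x_v$ to an interval of length $2ta_v\sqrt{B/\beta}$. Summing over constraints,
$$\sum_c\mu_\beta(d_c\le t)\le2t\sqrt{B/\beta}\,(\Delta+4)\sum_va_v\,\mathbb EM_v=t\cdot\widetilde O(n\Delta/\sqrt\beta).\qquad∎$$

### E.4 Putting Everything Together

*Proof of Theorem 3.3.* We first check the hypotheses of Lemma 3.2. Each gradient has at most $2B$ nonzero entries. By (5) and Lemma E.2, the polytope contains the ball of radius $\sqrt\beta/(2\sqrt B)$ about $y=0$.

In the $x$-coordinates, any two gradients are opposite or form an angle with sine at least $1/\sqrt2$. The change of coordinates has polynomial condition number, so these sines remain at least $1/\mathrm{poly}$. By Lemma E.4, we may take $C_b=n\Delta/\sqrt b$.

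By Lemma E.3 and Markov's inequality, the bounds $D_b=100JR\sqrt b\,(1+\log(n+1))$ hold for all $b$ with probability $0.99$.

At $\beta_+$, a standard Gaussian $y$ violates a given constraint with probability at most $e^{-\beta_+/(8B)}=\epsilon/(100m)$. It therefore serves as the initial sample, and
$$e^{-F(\beta_+)}\,\frac{e(P)}{n!}=\int_{O_P}e^{-\beta_+H}\,dx=(1-\epsilon')\Big(\frac{2\pi}{\beta_+}\Big)^{n/2}\prod_va_v$$
for some $\epsilon'\in[0,\epsilon/100]$. Also $F(\beta_-)\le2R^2\beta_-\le\epsilon$.

Lemma D.1 thus gives $\log e(P)$ within $3\epsilon$, in time
$$\widetilde O\Big(\sum_b\big(1+n\sqrt b\,\epsilon^{-2}\big)\frac{n\Delta}{\sqrt b}\Big)=\widetilde O(n^2\Delta\epsilon^{-2}).$$
The failure probabilities sum to less than $0.1$. Rescaling $\epsilon$ completes the proof. ∎

## F Degree Reduction: Proof of Theorem 3.4

### F.1 Choosing the Extra Relations

Draw a linear extension $\sigma$ with Algorithm 1. We treat it as exactly uniform, at a cost of $0.01$ in probability. The words *earlier* and *later* refer to its order $<_\sigma$.

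**Lemma F.1.** *There is a bound $q=\Theta(\sqrt n\log n)$ such that, in time $\widetilde O(n^2)$ and with probability $0.97$, we can find a set $S$ of at most $q$ elements and a set $E$ of at most $5n$ new edges with the following properties.*

1. *Every new edge goes forward in $\sigma$ and has an endpoint in $S$.*
2. *The order $P'$ generated by $P$ and $E$ is the closure of an $O(\sqrt n)$-thin digraph, which we also find.*
3. *$\log(e(P)/e(P'))=O(q\log n)$.*

*Proof.* Let $k=\lceil\sqrt n\rceil$. For non-minimal $v$, let $\mathrm{last}(v)$ be its latest predecessor. Given a set $Z$ of non-minimal *pivots*, let $\mathrm{top}(u)$ be the earliest element of
$$\{\mathrm{last}(v):v\in Z,\ u\prec v\},$$
or $+\infty$ if this set is empty. Then $u\le_\sigma\mathrm{top}(u)$. Call $v$ *bad* if at least $k$ of its predecessors $u$ have $\mathrm{top}(u)>_\sigma\mathrm{last}(v)$. Adding pivots creates no bad elements.

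**Removing bad elements.** Start with $Z=\emptyset$. In each round, add $t=\lceil4n/k\rceil$ independent uniform samples from the current bad set $\mathcal B$.

Fix $u$, and list its successors in $\mathcal B$ in order of $\mathrm{last}(\cdot)$. After the round, those with $\mathrm{last}(v)<_\sigma\mathrm{top}(u)$ all precede the first sampled entry of the list. Their expected number is at most
$$\sum_{j=1}^{|\mathcal B|}(1-j/|\mathcal B|)^t\le|\mathcal B|/t .$$
Summing over $u$, the expected number of elements that remain bad is at most $n|\mathcal B|/(tk)\le|\mathcal B|/4$. After $O(\log n)$ rounds of cost $O(n^2)$ each, none remain, with probability $0.99$.

**The edges.** If $v$ has at least $k$ predecessors, let $\mathrm{bot}(v)$ be the $k$-th latest of their values $\mathrm{top}(u)$, counted with multiplicity. Since $v$ is not bad, $\mathrm{bot}(v)\le_\sigma\mathrm{last}(v)<_\sigma v$.

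Let $S_1=\{\mathrm{last}(v):v\in Z\}$. Create the edges $\mathrm{bot}(v)\to v$, and the edges $u\to\mathrm{top}(u)$ whenever $\mathrm{top}(u)\notin\{u,+\infty\}$. Repeat the whole construction with $P$ and $\sigma$ reversed, obtaining $S_2$ and further edges. Finally, create a path through $S=S_1\cup S_2$ in the order $\sigma$. These edges form $E$, and Property 1 holds.

A relation $u\prec v$ with $\mathrm{top}(u)\le_\sigma\mathrm{bot}(v)$ follows from $E$, so we discard it. Each element keeps fewer than $k$ incoming relations. Discarding symmetrically leaves fewer than $k$ outgoing ones. We also discard all edges inside $S$ other than the path. What remains is $(2k+4)$-thin and generates $P'$, which is Property 2.

**The number of extensions.** The order $P'$ is determined by the pairs $(v,\mathrm{last}(v))$ for pivots $v$, their reversed counterparts, and the ordering of $S$. So it belongs to a fixed family of $N=e^{O(q\log n)}$ orders. By a union bound, $\sigma$ extends some member with fewer than $e(P)/(100N)$ extensions with probability at most $0.01$. Since $\sigma$ extends $P'$, Property 3 follows. ∎

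### F.2 Cost of Imposing the Relations

Let $\mu_0$ be the standard Gaussian conditioned on $K_P$. We cool with
$$H(x)=\sum_{(u,v)\in E}(x_u-x_v)_+ .$$
Then $\mu_\beta$ has the form (2) with $g=\beta H$, and $K_{P'}=K_P\cap\{H=0\}$.

Let $\beta_+=200qn/\epsilon$, and let $D=C_0q\log(n/\epsilon)$ for a large constant $C_0$. By Lemma F.1, $F(\beta)\le D$ for every $\beta$. Let $V(x)$ be the number of *violated* edges, meaning the $(u,v)\in E$ with $x_u>x_v$.

**Lemma F.2.** *Under $\mu_\beta$ we have $\mathbb E\|x\|_1\le n$, $\ \beta\,\mathbb EH\le D$ and $\beta\,\mathbb EV\le2qn$.*

*Proof.* Identity (4) with $z=0$ gives $\mathbb E|x|^2+\beta\,\mathbb EH=n$, which implies the first bound. The second is $\beta F'(\beta)\le F(\beta)$.

For the third, put
$$w_v=|\{s\in S:s<_\sigma v\}|+|\{s\in S:s\le_\sigma v\}|\in[0,2q].$$
This vector is nondecreasing along $\sigma$, and it increases by at least $1$ along each edge of $E$. The left side of (3) is therefore nonnegative, and
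$$0\le\mathbb E\langle w,x\rangle+\beta\,\mathbb E\langle w,\nabla H\rangle\le2qn-\beta\,\mathbb EV.\qquad∎$$

**Lemma F.3.** *For $\beta\le\beta_+$, the billiard step for $\mu_\beta$ has stationary cost $\widetilde O(n^2)$.*

*Proof.* Between meetings of coordinates, $x_v(t)=A_v\cos t+A_v'\sin t-\beta\,\partial_vH$. We maintain the sorted order, together with a heap of the next meeting times of adjacent pairs.

When two elements meet, they exchange velocities if they are comparable in $P$. Otherwise they exchange ranks, and we update their two forces if they form an edge of $E$. Each meeting costs $O(\log n)$, so it remains to count meetings.

Fix a chamber $Q$ of $K_P$, and let $\lambda_{Q,j}$ be the boundary weight of its facet between ranks $j$ and $j+1$. By Fact A.1, the expected number of meetings is $O(\sum_{Q,j}\lambda_{Q,j})$. Apply (3) on $Q$, with $w$ the indicator of the elements of rank above $j$. This gives
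$$\lambda_{Q,j}\le\int_Q(\|x\|_1+\beta V_j)\,d\mu_\beta,$$
where $V_j$ counts the violated edges that span the $j$-th gap. Summing and using Lemma F.2,
$$\sum_{Q,j}\lambda_{Q,j}\le n^2+\beta\,\mathbb E\sum_{(u,v)\in E}\big(\operatorname{rank}u-\operatorname{rank}v\big)_+ . \tag{6}$$

Cut the real line into at most $n$ intervals of Gaussian measure $D/n$, the last possibly smaller. Under $\mu_0$, the unlabelled coordinates are independent Gaussians. By a Chernoff bound, some interval contains more than $6D$ of them with probability at most $n2^{-6D}$. Since $\mu_\beta\le e^D\mu_0$, this event has probability at most $ne^{-3D}$ under $\mu_\beta$. Its contribution to (6) is at most $5n^3\beta_+e^{-3D}\le1$.

Outside this event, any interval of length $t$ contains at most $6nt+12D$ coordinates. By Lemma F.2, the right side of (6) is therefore at most
$$n^2+1+6n\beta\,\mathbb EH+12D\beta\,\mathbb EV\le n^2+1+6nD+24Dqn .$$
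This is $\widetilde O(n^2)$, because $Dq=\widetilde O(n)$. ∎

### F.3 Putting Everything Together

*Proof of Theorem 3.4.* Construct $P'$ by Lemma F.1. By Lemma F.2,
$$1\ge e^{F(\beta_+)}\,\frac{e(P')}{e(P)}=\mu_{\beta_+}(V=0)\ge1-\epsilon/100 .$$
So $F(\beta_+)$ is within $\epsilon$ of the required logarithm.

The same inequality shows that $\mu_{\beta_+}$ is within total variation $\epsilon/100$ of the Gaussian conditioned on $K_{P'}$. We compute the matrix of $P'$ in time $O(n^{5/2})$, and sample the latter law with Algorithm 1 and the lift of Appendix B.

Since $\mathbb E_{\mu_0}H\le5n\,\mathbb E_{\mu_0}\|x\|_1\le5n^2$, taking $\beta_-\le\epsilon/(5n^2)$ gives $F(\beta_-)\le\epsilon$. Apply Lemma D.1 with $D_b=D=\widetilde O(\sqrt n)$ and $C_b=n^2$. It estimates $\log(e(P)/e(P'))$ within $3\epsilon$ in time $\widetilde O(n^{5/2}\epsilon^{-2})$.

The failure probabilities sum to less than $0.1$. Rescaling $\epsilon$ completes the proof. ∎
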